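\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\gn}[1]{\lvert#1\rvert_{\cG}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Selection of the fastest diffuser in random parabolic competition systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
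\maketitle

\begin{abstract}
Competition among finitely many species that differ only in their diffusion rates is considered on a flat torus. The common growth rate is a Gaussian field, white in time and stationary in space. The first main result states that the principal Lyapunov exponent of a rare invader has the sign of the invader's diffusion rate minus the resident's. The second states that the fastest diffuser, if it is viable on its own, almost surely drives all the other species to extinction at an exponential rate. The number of species, their diffusion rates, the dimension and the strength of the noise are arbitrary. The exclusion persists under weak permanent heterogeneity and short time correlations.
\end{abstract}

\section{Introduction}

The principal Lyapunov exponent of a linear parabolic equation decides whether a rare population can establish itself in a changing environment. Hutson, Shen and Vickers \cite{HSV} and Mierczy\'nski and Shen \cite{MS} proved that, when the zero order coefficients depend on time, this exponent is at least the principal eigenvalue of the time-averaged equation. Thus time variation helps a diffusing population. For the evolution of dispersal one needs to know more, namely \emph{which} of several competing populations it helps most.

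The standard model for this question is
\begin{equation}\label{system}
\p_t u_i=d_i\Delta u_i+u_i\bigl(c(t,x)-U\bigr),\qquad U=\sum_{j=1}^n u_j,\qquad i=1,\dots,n,
\end{equation}
where $0<d_1<\dots<d_n$. For nonconstant $c=c(x)$, Hastings \cite{Has} showed that a slower diffuser always invades a faster one. Dockery, Hutson, Mischaikow and Pernarowski \cite{DHMP} proved that the slower one wins when $n=2$, and conjectured that the slowest wins for every $n$. This has been proved for clustered rates \cite{CL}, for large rates \cite{LL}, for $n=3$ \cite{QW}, and for habitats of limited contrast \cite{YL}.

Much less is known when $c$ depends on time, because the principal exponent is then not given by a Rayleigh quotient and need not be monotone in the diffusion rate. For periodic $c$, Hutson, Mischaikow and Pol\'a\v{c}ik \cite{HMP} found parameter regimes in which the faster of two species is selected, regimes in which the slower is selected, and regimes of coexistence. Ecologists have long argued from patch models that unpredictable fluctuations favor dispersal when all sites are alike on average; see \cite{MJK}, \cite{LCH}, \cite{MH}. Rigorous results for patch models driven by white noise include \cite{ERSS}, without density dependence, and \cite{EHS}, for the limit of rapid movement. We know of no earlier theorem for \eqref{system} in which the faster diffuser wins for every pair of rates, even for $n=2$.

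Our aim is to prove such a theorem for every $n$. Let $D=\RR^N/\Gamma$ be a flat torus, with Lebesgue measure normalized to one. We take
\begin{equation}\label{noise}
c=r+\dot W,\qquad
W_t(x)=\sum_{p}\sigma_p\bigl(\beta_p(t)\cos p\cdot x+\tilde\beta_p(t)\sin p\cdot x\bigr).
\end{equation}
Here $r\in\RR$, the sum contains one vector from each pair $\pm p$ with $p\cdot\Gamma\subset2\pi\mathbb Z$, and the $\beta_p,\tilde\beta_p$ are independent standard Brownian motions. We make two standing assumptions.
\begin{itemize}
\item[(A1)] $\sum_p|\sigma_p|(1+|p|)^3<\infty$.
\item[(A2)] $\sigma_p\ne0$ for at least one $p\neq0$.
\end{itemize}
They cover every spatially smooth and stationary Gaussian noise that is white in time and not constant in space. The product $u_i\dot W$ is taken in the Stratonovich sense. The It\^o interpretation only changes the constant $r$.

Let $\lambda(d)$ be the principal Lyapunov exponent of $\p_tv=d\Delta v+cv$. The averaging inequality of \cite{MS} takes here the form $\lambda(d)\ge r$. If $\lambda(a)>0$, the logistic equation
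\begin{equation}\label{logistic}
\p_tu=a\Delta u+u(c-u)
\end{equation}
has a positive stationary solution $u$, unique in law. We then write $\Lambda(a,b)$ for the principal Lyapunov exponent of
\begin{equation}\label{invader}
\p_tv=b\Delta v+(c-u)v .
\end{equation}
It is the growth rate of a rare species with diffusion rate $b$ among residents with rate $a$. We prove the following.

{\em
\begin{itemize}
\item[1)] Moving diffusivity from the resident to the invader helps the invader: if $\lambda(a)>0$, then $\Lambda(a,b+\delta)>\Lambda(a+\delta,b)$ for all $b,\delta>0$. Consequently $\Lambda(a,b)$ has the sign of $b-a$ \textup{(}Theorem~\ref{thm-invasion}\textup{)}.
\item[2)] If $\lambda(d_n)>0$, in particular if $r>0$, then for every positive solution of \eqref{system} the densities $u_1,\dots,u_{n-1}$ almost surely decay exponentially, and $u_n$ approaches the stationary solution of its logistic equation. If $\lambda(d_n)\le0$, no species persists \textup{(}Theorem~\ref{thm-exclusion}\textup{)}.
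\item[3)] For given diffusion rates, the fastest species still excludes the others in all environments sufficiently close in law to \eqref{noise}. These need not be Gaussian, white or homogeneous, and they include bounded smooth random coefficients of the kind considered in \cite{MS} \textup{(}Theorem~\ref{thm-robust}\textup{)}.
\end{itemize}
}

Results 1) and 2) are the counterparts, with the order reversed, of Hastings' theorem and of the full conjecture of \cite{DHMP}. They do not bear on the autonomous conjecture itself. Our proof of 1) uses translations, which is why the habitat is a torus. Remark~\ref{rem-sharp} explains why white noise is needed if all rates are to be covered at once.

The main new step is 1). We observe the population from a frame that performs an independent Brownian motion, which does not change the law of the noise. Junk \cite{Junk} used this invariance, with Jensen's inequality, to show that the Lyapunov exponent of the linear parabolic Anderson model is nondecreasing in the diffusion constant. That argument alone does not apply to \eqref{invader}, since the law of the potential $-u$ does change. We therefore average over the frame twice. The first average keeps the original noise fixed and adds diffusion to the invader. The second keeps fixed the noise seen in the moving frame and adds diffusion to the resident. The resulting convexity inequalities all point the same way.

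To pass from 1) to 2) we use occupation measures and invasion rates, as in the theory of stochastic persistence \cite{SBA}, \cite{HN}; see \cite{FS} for stochastic partial differential equations. Coexistence is ruled out by time averaging. As in Kapitza's pendulum, a rapid oscillation of the environment creates an effective potential, and here that potential is proportional to $d_i$.

Section~\ref{sec-lemmas} contains the basic estimates. Section~\ref{sec-skew} introduces a skew-product that also keeps track of absent species. The exponents $\lambda$ and $\Lambda$ are constructed in Section~\ref{sec-exponents}, and Section~\ref{sec-averaging} contains the averaging argument. The main theorems are stated and proved in Section~\ref{sec-main}.

\section{Notation and elementary lemmas}\label{sec-lemmas}

We write $\norm{\cdot}$ for the maximum norm on $D$ and $\int f$ for the integral over $D$. The sets of nonnegative and of strictly positive functions in $C(D)$ are denoted by $C_+$ and $C_{++}$. Constants $C$ may depend on $D$ and on the diffusion rates. In Sections~\ref{sec-lemmas}--\ref{sec-exponents} the rates need not be ordered or distinct.

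An \emph{environment} is a path $G\in C([0,\infty),C^3(D))$ with $G_0=0$. It stands for the coefficient $c=\dot G$. By (A1), $G_t=rt+W_t$ is almost surely an environment, which we call the \emph{white environment}. Let $\cG$ be the separable Banach space of all $g\in C([0,1],C^3(D))$ with $g_0=0$, with the supremum norm $\gn{\cdot}$. We cut an environment into the pieces
\[
g^k=(G_{k+t}-G_k)_{0\le t\le1}\in\cG,\qquad k=0,1,\dots
\]
In the white environment the pieces are independent and have a common Gaussian law $Q$. By Fernique's theorem, $\gn{g}$ has all exponential moments under $Q$.

For a continuous function $q(t,x)\ge0$, the equation $\p_tv=d\Delta v+(\dot G-q)v$ means that $z=e^{-G}v$ solves
\begin{equation}\label{z-eq}
\p_tz=d\bigl(\Delta z+2\nabla G\cdot\nabla z+(\Delta G+|\nabla G|^2)z\bigr)-qz .
\end{equation}
This gives the usual solution if $G$ is $C^1$ in time, and the Stratonovich solution in the white environment. Solutions of \eqref{z-eq} are taken in the mild sense. They depend continuously on $G$, $q$ and the initial value, and they are classical where $q$ is H\"older continuous in $x$ (see \cite[Chapter~1]{Fri}). We denote the evolution operator for $v$ by $\Phi^d_q(t,s)$. Equations \eqref{system} and \eqref{logistic} are interpreted in the same way.

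\begin{lemma}\label{lem-linear}
Let $f\in C_+\setminus\{0\}$, let $q,q'\ge0$, and write $g=g^0$.
\begin{itemize}
\item[{\rm(1)}] $\Phi^d_q(t,s)f\le\exp\bigl(\int_s^t\max_D(q'-q)\,d\tau\bigr)\,\Phi^d_{q'}(t,s)f$.
\item[{\rm(2)}] With $K=C(1+\gn g^2)$ and $0\le s\le t\le1$,
\begin{gather*}
\norm{\Phi^d_q(t,s)f}\le e^K\norm f,\qquad
\norm{\Phi^d_q(1,0)f}\le e^K\textstyle\int f,\\
\bigl|\ln\textstyle\int\Phi^d_q(1,0)f-\ln\int f\bigr|\le K+\max_{[0,1]\times D}q .
\end{gather*}
\item[{\rm(3)}] Suppose that $\int f=1$, that $1\le t-s\le3$, and that $q$ and $\norm{G_\tau-G_s}_{C^3}$ are at most $R$ on $[s,t]$. Then $\Phi^d_q(t,s)f$ lies in a compact subset of $C_{++}$ depending only on $R$, $d$ and $D$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) and the first bound in (2) follow from the comparison principle for \eqref{z-eq}. The last bound in (2) follows from
\[
\frac{d}{dt}\int z=\int\bigl(d|\nabla G|^2-d\Delta G-q\bigr)z .
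\]
On bounded time intervals the fundamental solution of \eqref{z-eq}, lifted to $\RR^N$, satisfies two-sided Gaussian bounds and interior H\"older estimates. The constants depend only on $N$, $d$, the length of the interval and the supremum norms of the coefficients \cite{Aro}. This gives (3). For the middle bound in (2) we may take $q=0$. Put $\tau=(1+\gn g^2)^{-1}$. After parabolic rescaling of $[0,\tau]$ to $[0,1]$ the coefficients are bounded by $C$, so $\norm{z(\tau)}\le C\tau^{-N/2}\int f$. Now use the comparison principle on $[\tau,1]$.
\end{proof}

Let $v(t)=\Phi^d_q(t,0)f$, and suppose that $\gn{g^k}^2=o(k)$. Part (2) gives
\begin{equation}\label{sup-mass}
\ln\textstyle\int v(k+1)-o(k)\le\ln\norm{v(t)}\le\ln\int v(k-1)+o(k),\qquad k\le t\le k+1 .
\end{equation}
Exponential growth rates can therefore be computed from the total mass at integer times.

\begin{lemma}\label{lem-bounds}
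For initial data in $C_+^n$, system \eqref{system} has a unique global nonnegative solution. It depends continuously on the data and on $G$, and with $g=g^0$,
\[
\norm{U(1)}\le Ce^{3\gn g},\qquad
\max_{0\le t\le1}\norm{U(t)}\le C(1+\norm{U(0)})e^{3\gn g}.
\]
\end{lemma}

\begin{proof}
Local existence, uniqueness, positivity and continuous dependence are standard. On $[0,1]$ the zero order terms in the equation for $z_i=e^{-G}u_i$ are at most $Kz_i-e^{-\gn g}z_i^2$, where $K=C(1+\gn g^2)$. Hence $z_i$ lies below each of the spatially constant supersolutions $e^{\gn g}(K+1/t)$ and $\norm{u_i(0)}+Ke^{\gn g}$. This gives both bounds, and global existence follows by iteration.
\end{proof}

\begin{lemma}\label{lem-tracking}
Let $u>0$ solve \eqref{logistic}. Let $w>0$ be a component of a solution of \eqref{system} with the same diffusion rate $a$ and the same environment. Put
\[
\rho=U-w,\qquad y=u/w-1,\qquad A(t)=\int_0^t\min_Du(s)\,ds .
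\]
Then
\begin{equation}\label{tracking}
\norm{y(t)}\le e^{\int_0^t\norm{\rho(s)}ds}\Bigl(e^{-A(t)}\norm{y(0)}+\int_0^te^{A(s)-A(t)}\norm{\rho(s)}\,ds\Bigr).
\end{equation}
If $A(t)/t$ has a finite positive limit and $\norm{\rho(t)}$ decays exponentially, then the right-hand side decays exponentially.
\end{lemma}

\begin{proof}
The factor $e^G$ cancels in $u/w$, and a direct computation gives
\[
\p_ty=a\Delta y+2a\nabla\ln w\cdot\nabla y+(\rho-u)y+\rho .
\]
The maximum principle yields \eqref{tracking}. For the last assertion, split the integral at $t/2$.
\end{proof}

We also need the Feynman--Kac formula. For a continuous random path $\gamma$ independent of $W$ put
\[
I_s^t(\gamma)=r(t-s)+\int_s^tW(d\tau,\gamma_\tau),
\]
where $W(d\tau,x)=\sum_p\sigma_p(\cos p\cdot x\,d\beta_p(\tau)+\sin p\cdot x\,d\tilde\beta_p(\tau))$.

\begin{lemma}\label{lem-FK}
Let the environment be white, and let $q\ge0$ and $f,\phi\in C_+$ be possibly random. Let $X$ be a Brownian motion with generator $d\Delta$, independent of $(W,q,f,\phi)$, and put $\gamma_\tau=x+X_\tau-X_s$. Then almost surely
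\[
\int\phi\,\Phi^d_q(t,s)f=\int_Df(x)\,\EE_X\Bigl[\phi(\gamma_t)\exp\Bigl(I_s^t(\gamma)-\int_s^tq(\tau,\gamma_\tau)\,d\tau\Bigr)\Bigr]dx ,
\]
where $\EE_X$ is the expectation over $X$ only.
\end{lemma}

\begin{proof}
For a fixed environment $G$, replace $I_s^t(\gamma)$ by
\[
G_t(\gamma_t)-G_s(\gamma_s)-\int_s^t\nabla G_\tau(\gamma_\tau)\cdot dX_\tau-d\int_s^t\Delta G_\tau(\gamma_\tau)\,d\tau .
\]
If $G$ is $C^1$ in time, this equals $\int_s^t\dot G_\tau(\gamma_\tau)\,d\tau$ and the formula is classical. Both sides are continuous in $G$, so it holds for every fixed $G,q,f,\phi$. In the white environment, It\^o's product rule, applied to each term of \eqref{noise}, identifies the displayed expression with $I_s^t(\gamma)$.
\end{proof}

\section{The skew-product and its occupation measures}\label{sec-skew}

We describe each species by its mass and its profile. Let
\[
E=\bigl([0,\infty)\times\{\pi\in C_{++}:\textstyle\int\pi=1\}\bigr)^n ,
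\]
a Polish space. For $\xi=(m_i,\pi_i)_{i\le n}\in E$ put $U_\xi=\sum_im_i\pi_i$. Given $g\in\cG$, solve \eqref{system} on $[0,1]$ with $u_i(0)=m_i\pi_i$, and put $v_i=\Phi^{d_i}_U(1,0)\pi_i$. Define
\begin{gather*}
\kappa_i(\xi,g)=\ln\textstyle\int v_i,\qquad
\chi(\xi,g)=\displaystyle\int_0^1\min_DU(t)\,dt,\\
F(\xi,g)=\bigl(m_ie^{\kappa_i},\,e^{-\kappa_i}v_i\bigr)_{i\le n}.
\end{gather*}
These maps are continuous. If $m_i=0$, the $i$th profile follows the linearized equation of an absent species. The states at integer times satisfy $\xi_{k+1}=F(\xi_k,g^k)$. Initial data $u_i(0)\in C_+\setminus\{0\}$ determine states $\xi_k\in E$ for $k\ge1$.

Call a continuous function $\varphi$ on $E\times\cG$ \emph{admissible} if $|\varphi|$ is bounded by a multiple of
\[
H(\xi,g)=(1+\norm{U_\xi})e^{3\gn g},
\]
and write $\bar\varphi(\xi)=\int\varphi(\xi,g)\,Q(dg)$. By Lemmas~\ref{lem-linear} and~\ref{lem-bounds}, $\kappa_i$ and $\chi$ are admissible, and
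\begin{equation}\label{H-bound}
\norm{U_{\xi_k}}\le Ce^{3\gn{g^{k-1}}},\qquad
H(\xi_k,g^k)^2\le C\bigl(e^{12\gn{g^{k-1}}}+e^{12\gn{g^k}}\bigr).
\end{equation}
By the same lemmas, for each $R$ there is a compact set $E_R\subset E$ such that $\xi_k\in E_R$ whenever $\gn{g^{k-2}}\le R$ and $\gn{g^{k-1}}\le R$.

Let $\dist$ denote the bounded Lipschitz distance between probability measures on $\cG$.

\begin{definition}\label{def-close}
Let $G$ be a random environment adapted to a filtration $(\mathcal F_t)$, and let $Q_k$ be the conditional law of $g^k$ given $\mathcal F_k$. We call $G$ \emph{$(\varepsilon,M)$-close to white} if almost surely
\[
\limsup_{K\to\infty}\frac1K\sum_{k<K}\dist(Q_k,Q)\le\varepsilon,\qquad
\limsup_{K\to\infty}\frac1K\sum_{k<K}e^{12\gn{g^k}}\le M .
\]
\end{definition}

The white environment satisfies this with $\varepsilon=0$ and some $M$. The second condition implies $e^{12\gn{g^k}}=O(k)$. Hence \eqref{sup-mass} applies, and by Lemma~\ref{lem-bounds}
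\begin{equation}\label{growth}
\norm{U(t)}=O(t^{1/2})\qquad\text{as }t\to\infty .
\end{equation}

Define the occupation measures $\mu_K=\frac1K\sum_{k=2}^{K+1}\delta_{\xi_k}$. Let $\cM$ be the set of probability measures $\mu$ on $E$ such that
\[
\mu(E\setminus E_R)\le4Me^{-12R}\ \text{ for all }R,\qquad \int\norm{U_\xi}^2\,d\mu\le CM .
\]
It is weakly compact. For admissible $\varphi$, the map $\mu\mapsto\int\bar\varphi\,d\mu$ is continuous on $\cM$, by uniform integrability. If $G$ is $(\varepsilon,M)$-close to white, then almost surely $\mu_K\in\cM$ for all large $K$.

\begin{lemma}\label{lem-occupation}
Let $\varphi$ be admissible, $M\ge1$ and $\eta>0$. There is $\varepsilon>0$ such that, for every environment that is $(\varepsilon,M)$-close to white and all initial data, almost surely
\[
\limsup_{K\to\infty}\Bigl|\frac1K\sum_{k=2}^{K+1}\varphi(\xi_k,g^k)-\int\bar\varphi\,d\mu_K\Bigr|\le\eta .
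\]
\end{lemma}

\begin{proof}
Truncation at level $L$ changes $\varphi$ by at most a multiple of $H^2/L$. By \eqref{H-bound} we may therefore assume that $\varphi$ is bounded. By the law of large numbers for bounded martingale differences we may then replace $\varphi(\xi_k,g^k)$ by $\int\varphi(\xi_k,g)\,Q_k(dg)$.

The map $(\xi,Q')\mapsto\int\varphi(\xi,g)\,Q'(dg)$ is jointly continuous. So for each $R$ there is $\varepsilon_R>0$ such that it differs from $\bar\varphi(\xi)$ by at most $\eta/2$ when $\xi\in E_R$ and $\dist(Q',Q)\le\varepsilon_R$. The indices $k$ for which $(\xi_k,Q_k)$ violates these conditions have upper density at most $2Me^{-12R}+\varepsilon/\varepsilon_R$. Take $R$ large, and then $\varepsilon$ small.
\end{proof}

From now on the environment is white unless stated otherwise. Then $(\xi_k)$ is a Markov chain, and the words \emph{invariant} and \emph{ergodic} always refer to this chain. Random initial data are always independent of $W$. Every invariant measure is a mixture of ergodic ones, and if $\xi_0$ has an ergodic law, then $(\xi_k,g^k)$ is a stationary ergodic sequence (see \cite{Kif}).

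Fix bounded continuous functions $f_1,f_2,\dots$ on $E$ that separate probability measures. A measure $\mu$ is invariant if and only if $\int(\overline{f_j\circ F}-f_j)\,d\mu=0$ for all $j$. In any environment,
\begin{gather}
\frac1K\sum_{k=2}^{K+1}f_j\circ F(\xi_k,g^k)=\int f_j\,d\mu_K+O(1/K),\label{tele1}\\
\sum_{k=2}^{K+1}\kappa_i(\xi_k,g^k)=\ln\textstyle\int u_i(K+2)-\ln\int u_i(2)\quad\text{if }u_i\not\equiv0 .\label{tele2}
\end{gather}
Lemma~\ref{lem-occupation} and \eqref{growth} now show that in the white environment, almost surely,
\begin{equation}\label{limit-points}
\begin{gathered}
\text{every limit point $\mu$ of $(\mu_K)$ is invariant, and}\\
\textstyle\int\bar\kappa_i\,d\mu\le0\ \text{ for each $i$ with }u_i\not\equiv0 .
\end{gathered}
\end{equation}

Let $\mu$ be ergodic. Admissible functions are integrable for $\mu\otimes Q$ by \eqref{H-bound}. The set $\{m_i>0\}$ is invariant, so its measure is $0$ or $1$. Put $S(\mu)=\{i:\mu(m_i>0)=1\}$. Then
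\begin{equation}\label{zero-growth}
\int\bar\kappa_i\,d\mu=0\qquad\text{for }i\in S(\mu).
\end{equation}
Indeed, along the stationary chain $k^{-1}\ln\int u_i(k)$ tends to this integral by Birkhoff's theorem, and it tends to zero in probability by stationarity.

\section{Stationary solutions and principal Lyapunov exponents}\label{sec-exponents}

\begin{proposition}\label{prop-lambda}
For each $d>0$ there is a number $\lambda(d)\ge r$ such that, for every $f\in C_{++}$, we have $k^{-1}\ln\int\Phi^d_0(k,0)f\to\lambda(d)$ almost surely and in $L^1$. For an ergodic measure $\mu$ and every $i$,
\begin{equation}\label{lambda-bound}
\int\bar\kappa_i\,d\mu\le\lambda(d_i)-\int\bar\chi\,d\mu ,
\end{equation}
and $\int\bar\kappa_i\,d\mu=\lambda(d_i)$ if $S(\mu)=\emptyset$. In particular $\lambda(d_i)>0$ for $i\in S(\mu)$.
\end{proposition}

\begin{proof}
Consider the chain with one species and zero mass. By \eqref{limit-points} it has an invariant measure, and hence an ergodic one. Birkhoff's theorem gives a deterministic almost sure limit for at least one $f\in C_{++}$. Every other $f\in C_{++}$ lies between two positive multiples of that one. The increments $\kappa_1(\xi_k,g^k)$ are bounded in $L^2$, so the convergence also holds in $L^1$.

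For $v=\Phi^d_0(\cdot,0)1$ we have $\frac{d}{dt}\int(\ln v-G)=d\int|\nabla\ln v|^2\ge0$. Thus $\ln\int v(t)\ge\int\ln v(t)\ge\int G_t$, and $\lambda(d)\ge r$.

Inequality \eqref{lambda-bound} follows from Lemma~\ref{lem-linear}(1) with $q=U$ and $q'=0$. If $S(\mu)=\emptyset$, then $U=0$. Otherwise $\int\bar\chi\,d\mu>0$, and \eqref{zero-growth} gives the last assertion.
\end{proof}

\begin{proposition}\label{prop-Lambda}
Suppose that $\lambda(a)>0$.
\begin{itemize}
\item[{\rm(1)}] Equation \eqref{logistic} has a unique stationary law $\nu_a$ on $C_{++}$. There is $\alpha(a)>0$ such that every positive solution satisfies $t^{-1}\int_0^t\min_Du\,ds\to\alpha(a)$ almost surely.
\item[{\rm(2)}] For each $b>0$ there is a number $\Lambda(a,b)$ such that, for every positive solution $u$ of \eqref{logistic} and every $f\in C_{++}$, almost surely
\[
\lim_{k\to\infty}\frac1k\ln\int\Phi^b_u(k,0)f=\lim_{t\to\infty}\frac1t\ln\norm{\Phi^b_u(t,0)f}=\Lambda(a,b).
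\]
The first limit also holds in $L^1$ if $\EE\norm{u(0)}^2<\infty$.
\item[{\rm(3)}] $\Lambda(a,a)=0$ and $\Lambda(a,b)\le\lambda(b)-\alpha(a)$.
\end{itemize}
\end{proposition}

\begin{proof}
Start the chain with two species, of rates $a$ and $b$, from $m_1>0$ and $m_2=0$. By \eqref{limit-points} there is an invariant measure on $\{m_2=0\}$ for which the integral of $\bar\kappa_1$ is nonpositive. Since $\lambda(a)>0$, it has an ergodic component $\mu$ with $S(\mu)=\{1\}$. Let $u^*$ be the first density when $\xi_0$ has law $\mu$. Birkhoff's theorem and \eqref{sup-mass} give the limits in (1) and (2) for $u^*$, with $\alpha(a)=\int\bar\chi\,d\mu$ and $\Lambda(a,b)=\int\bar\kappa_2\,d\mu$. As before, the choice of $f$ is immaterial.

Let $u$ be any other positive solution with the same noise. Lemma~\ref{lem-tracking} with $\rho=0$, together with \eqref{growth}, shows that $\norm{u-u^*}\to0$ exponentially. By Lemma~\ref{lem-linear}(1) the limits for $u$ are the same as for $u^*$. Convergence in $L^1$ follows from \eqref{H-bound}.

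The convergence of $u-u^*$ also shows that the law $\nu_a$ of $u^*(0)$ is the only law on $C_{++}$ preserved by the time-one transition. The law of $u^*(t)$ is preserved by that transition too, so it equals $\nu_a$ for every $t$. Finally, (3) follows from \eqref{zero-growth} and \eqref{lambda-bound}.
\end{proof}

\begin{definition}
We call $\Lambda(a,b)$ the \emph{invasion exponent} of the rate $b$ against the rate $a$.
\end{definition}

By Propositions~\ref{prop-lambda} and~\ref{prop-Lambda}, an ergodic measure with $S(\mu)=\{j\}$ satisfies
\begin{equation}\label{single}
\lambda(d_j)>0,\qquad\int\bar\chi\,d\mu=\alpha(d_j),\qquad\int\bar\kappa_i\,d\mu=\Lambda(d_j,d_i)\ \text{ for all }i .
\end{equation}

\section{Time averaging}\label{sec-averaging}

We return to the ordering $d_1<\dots<d_n$. In this section we show that a single wave vector of the noise can steer any community toward a state in which only its fastest member is present.

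\begin{proposition}\label{prop-support}
Let $\mu$ be ergodic with $S=S(\mu)\ne\emptyset$, and let $j=\max S$. Let $\Sigma\subset C_+^S$ be the support of the law of $(m_i\pi_i)_{i\in S}$ under $\mu$. Then $\Sigma$ contains a point whose $j$th component lies in $C_{++}$ and whose other components are zero.
\end{proposition}

\begin{proof}
The time-one map of \eqref{system} is continuous in the data and in $g$, and $\mu$ is invariant. Hence this map sends $\Sigma$ into itself for every $g\in\supp Q$.

Take $p\ne0$ with $\sigma_p\ne0$. Choose $L>0$ so large that the numbers
\[
r_i=r+\tfrac12d_iL^2|p|^2
\]
are positive. For integers $\ell\ge1$ put $\psi_\ell(t,x)=L\cos(p\cdot x-2\pi\ell t)$. At $t=0$ and $t=1$ this equals $\psi(x)=L\cos p\cdot x$. The path $\psi_\ell-\psi$ lies in the Cameron--Martin space of $W|_{[0,1]}$, so $rt+\psi_\ell-\psi\in\supp Q$.

Solve \eqref{system} on $[0,1]$ in this environment, starting from a point of $\Sigma$. The functions $\zeta_i=e^{-\psi_\ell}u_i$ and $Z=\sum_{i\in S}\zeta_i$ satisfy
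\[
\p_t\zeta_i=d_i\Delta\zeta_i+2d_i\Div(\zeta_i\nabla\psi_\ell)+\zeta_i\bigl(r+d_i|\nabla\psi_\ell|^2-d_i\Delta\psi_\ell-e^{\psi_\ell}Z\bigr).
\]
Their initial values do not depend on $\ell$. They are bounded uniformly in $\ell$ by Lemma~\ref{lem-bounds}, and hence equicontinuous on $[0,1]\times D$ by Duhamel's formula for the heat equation. As $\ell\to\infty$ we have the weak-$*$ limits
\[
\nabla\psi_\ell\to0,\quad\Delta\psi_\ell\to0,\quad|\nabla\psi_\ell|^2\to\tfrac12L^2|p|^2,\quad e^{\psi_\ell}\to\vartheta:=\frac1{2\pi}\int_0^{2\pi}e^{L\cos s}\,ds .
\]
Every uniform limit point of $\zeta$ is therefore the unique solution, with the given initial values, of the averaged system
\begin{equation}\label{averaged}
\p_t\zeta_i=d_i\Delta\zeta_i+\zeta_i(r_i-\vartheta Z),\qquad i\in S .
\end{equation}
Since $\Sigma$ is closed, a solution of \eqref{averaged} with $e^\psi\zeta(0)\in\Sigma$ satisfies $e^\psi\zeta(k)\in\Sigma$ for all $k=1,2,\dots$

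Choose such a solution with all components strictly positive. It is bounded by the maximum principle, and hence uniformly continuous on $[1,\infty)\times D$. Moreover
\[
\frac{d}{dt}\int(\vartheta Z-r_j\ln\zeta_j)
=-\int\Bigl((\vartheta Z-r_j)^2+\vartheta\sum_{i\in S}(r_j-r_i)\zeta_i+r_jd_j|\nabla\ln\zeta_j|^2\Bigr).
\]
The functional on the left is bounded below, and $r_j>r_i$ for $i\in S\setminus\{j\}$. So $(\vartheta Z-r_j)^2$ and the $\zeta_i$ with $i\neq j$ are integrable over $[1,\infty)\times D$. By uniform continuity they tend to zero uniformly. The limit of $e^\psi\zeta(k)$ is the required point, with $j$th component $r_je^\psi/\vartheta$.
\end{proof}

\section{Invasion and exclusion}\label{sec-main}

We now state the main results. In the first two theorems the environment is white.

\begin{theorem}\label{thm-invasion}
The function $\lambda$ is nondecreasing. If $\lambda(a)>0$, then
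\begin{itemize}
\item[{\rm(1)}] $\Lambda(a,b+\delta)>\Lambda(a+\delta,b)$ for all $b,\delta>0$;
\item[{\rm(2)}] $\Lambda(a,b)>0$ for all $b>a$, and $\Lambda(a,b)<0$ for all $0<b<a$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm-exclusion}
Let $n\ge2$ and $0<d_1<\dots<d_n$. Let $(u_i)$ solve \eqref{system} with $u_i(0)\in C_+\setminus\{0\}$ for all $i$.
\begin{itemize}
\item[{\rm(1)}] If $\lambda(d_n)>0$, then almost surely
\[
\lim_{t\to\infty}\frac1t\ln\norm{u_i(t)}=\Lambda(d_n,d_i)<0\qquad\text{for all }i<n ,
\]
and $\norm{u^*(t)/u_n(t)-1}\to0$ exponentially. Here $u^*$ is a positive stationary solution of \eqref{logistic} with $a=d_n$, driven by the same noise.
\item[{\rm(2)}] If $\lambda(d_n)\le0$, then $t^{-1}\int_0^t\norm{U(s)}\,ds\to0$ almost surely.
\end{itemize}
\end{theorem}

In the next theorem $\lambda$, $\Lambda$ and $\alpha$ still refer to the white environment.

\begin{theorem}\label{thm-robust}
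Let $0<d_1<\dots<d_n$ with $\lambda(d_n)>0$, and let $M\ge1$ and $\eta>0$. There is $\varepsilon>0$ with the following property. In every environment that is $(\varepsilon,M)$-close to white, every solution of \eqref{system} with all $u_i(0)\in C_+\setminus\{0\}$ almost surely satisfies
\begin{gather*}
\limsup_{t\to\infty}\Bigl|\frac1t\ln\norm{u_i(t)}-\Lambda(d_n,d_i)\Bigr|\le\eta\qquad(1\le i\le n),\\
\liminf_{t\to\infty}\frac1t\int_0^t\min_DU(s)\,ds\ge\alpha(d_n)-\eta .
\end{gather*}
In particular, for small $\eta$, the densities $u_1,\dots,u_{n-1}$ decay exponentially and $\min_Du_n$ has a positive lower time average.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-invasion}]
Fix $a,b,\delta>0$ and an integer $T\geq3$. Let $u$ solve \eqref{logistic} with initial value $u_0$, where either $u_0=0$, or $\lambda(a)>0$ and $u_0$ has law $\nu_a$. By Lemma~\ref{lem-bounds}, $\max_{[0,T]\times D}u$ has all moments. Conditional expectations of $u$, $u^2$ and their translates can thus be taken in $C([0,T]\times D)$. The logarithms below are integrable by Lemma~\ref{lem-linear}(2).

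\smallskip
\emph{Step 1: a moving frame.} Let $B$ be a Brownian motion in $\RR^N$ with generator $\delta\Delta$ and $B_0=0$, independent of $(u_0,W)$. Put
\[
W'_t(x)=\int_0^tW(ds,x+B_s),\qquad \hat u(t,x)=u(t,x+B_t).
\]
The field $W'$ is obtained from \eqref{noise} by rotating each increment $(d\beta_p,d\tilde\beta_p)$ through an angle determined by $p\cdot B_s$. Conditionally on $(u_0,B)$ it therefore has the law of $W$. So \emph{each} of the triples $(u_0,W,B)$ and $(u_0,W',B)$ has independent components. The inverse rotation recovers $W|_{[0,t]}$ from $W'|_{[0,t]}$ and $B|_{[0,t]}$.

A prime will mark objects built from $W'$ instead of $W$. For a path $\gamma$ independent of $(W,B)$,
\begin{equation}\label{shear}
I_s^t(\gamma+B)=I'^{\,t}_s(\gamma).
\end{equation}
The same identity holds whenever the pair $(\gamma,B)$ is independent of $W$, as one sees by conditioning on that pair. Let $\cH_s$ be the completed $\sigma$-field generated by $u_0$, the whole of $W'$, and $B|_{[0,s]}$. Then $\hat u(s)$ is $\cH_s$-measurable, and the increments of $B$ after time $s$ are independent of $\cH_s$. Define
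\[
\bar u=\EE[\hat u\mid\cH_0],\qquad V=\EE[\hat u^2\mid\cH_0]-\bar u^2\ge0 .
\]

\emph{Step 2: the invader.} Put
\[
J=\int\Phi^{b+\delta}_u(T,0)1,\qquad J'(q)=\int\Phi'^{\,b}_q(T,0)1 .
\]
Let $X$ be a further independent Brownian motion, with generator $b\Delta$. Then $X+B$ has generator $(b+\delta)\Delta$. Apply Lemma~\ref{lem-FK} to $J$ with the motion $X+B$, and to $J'(\hat u)$ with the motion $X$. By \eqref{shear} the two integrands coincide, so
\[
J=\EE[J'(\hat u)\mid u_0,W].
\]
Jensen's inequality gives $\EE\ln J\ge\EE\ln J'(\hat u)$.

For fixed $W'$, the functional $q\mapsto\ln J'(q)$ is convex by Lemma~\ref{lem-FK} and H\"older's inequality, and it is Lipschitz continuous by Lemma~\ref{lem-linear}(1). We apply Jensen's inequality again, now conditionally on $\cH_0$, and obtain
\begin{equation}\label{two-jensen}
\EE\ln J\ge\EE\ln J'(\hat u)\ge\EE\ln J'(\bar u).
\end{equation}
If $u_0=0$, dividing by $T$ and letting $T\to\infty$ gives $\lambda(b+\delta)\ge\lambda(b)$. This special case is the argument of \cite{Junk}. From now on $u_0$ has law $\nu_a$.

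\smallskip
\emph{Step 3: the resident.} Let $u'$ solve \eqref{logistic} with diffusion rate $a+\delta$, noise $W'$ and initial value $u_0$. We compare $\bar u$ with $u'$.

Write $\tau_hf=f(\cdot+h)$ and $\Psi(t,s)=\tau_{B_t}\Phi^a_0(t,s)\tau_{-B_s}$. Duhamel's formula for $u$ becomes
\begin{equation}\label{duhamel}
\hat u(t)=\Psi(t,0)u_0-\int_0^t\Psi(t,s)\hat u(s)^2\,ds .
\end{equation}
Let $X$ now have generator $a\Delta$. By Lemma~\ref{lem-FK}, a translation of the variable $x$, and \eqref{shear},
\[
\int\phi\,\Psi(t,s)f=\int_Df(x)\,\EE_X\bigl[\phi(\gamma_t)\exp I'^{\,t}_s(\gamma)\bigr]dx,
\]
where $\gamma=x+(X-X_s)-(B-B_s)$. Given $\cH_s$, the path $\gamma$ on $[s,t]$ is a Brownian motion with generator $(a+\delta)\Delta$. Another application of Lemma~\ref{lem-FK} shows that, for $\cH_s$-measurable $f\in C_+$,
\[
\EE[\Psi(t,s)f\mid\cH_s]=\Phi'^{\,a+\delta}_0(t,s)f .
\]
The operator on the right is $\cH_0$-measurable. Conditioning \eqref{duhamel} on $\cH_0$ therefore gives
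\[
\bar u(t)=\Phi'^{\,a+\delta}_0(t,0)u_0-\int_0^t\Phi'^{\,a+\delta}_0(t,s)\bigl(\bar u(s)^2+V(s)\bigr)ds .
\]
The function $u'$ satisfies the same equation without $V$. Hence $w=u'-\bar u$ is the mild solution of the linear equation with potential $-(u'+\bar u)$, source $V$ and initial value zero. That is,
\[
w(t)=\int_0^t\Phi'^{\,a+\delta}_{u'+\bar u}(t,s)V(s)\,ds\ge0 .
\]
In particular $\bar u\le u'$, and so
\begin{equation}\label{gap}
w(t)\ge\int_0^t\Phi'^{\,a+\delta}_{2u'}(t,s)V(s)\,ds .
\end{equation}
By \eqref{two-jensen} and Lemma~\ref{lem-linear}(1),
\begin{equation}\label{exchange}
\EE\ln J\ge\EE\ln J'(u')+\int_0^T\EE\min_Dw(t)\,dt .
\end{equation}

\emph{Step 4: the last integral grows linearly in $T$.} Put
\[
Y_k=\int_k^{k+1}\!\!\int_D\Var\bigl(\hat u(t,x)\mid\cH_k\bigr)\,dx\,dt .
\]
We first check that all the $Y_k$ have the same law. On $[k,k+1]$, the function $\hat u$ is obtained from the three independent objects $\hat u(k)$, $g'^{\,k}$ and $B_{k+\cdot}-B_k$ by a rule that does not depend on $k$. The rule commutes with simultaneous translation of the first two objects. Hence $Y_k=Y(\hat u(k),g'^{\,k})$ for a fixed measurable function $Y$. Since $Q$ is translation invariant, the law of $Y(f,\cdot)$ under $Q$ does not change when $f$ is translated. As $\hat u(k)$ is a translate of $u(k)$, which has law $\nu_a$, the claim follows.

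Next we show that $\PP(Y_0>0)>0$. Suppose not. Then $\hat u(t)$ is $\cH_0$-measurable for $0<t\le1$, so
\[
\EE[\hat u(t)\mid u_0,B]=\tau_{B_t}\EE[u(t)\mid u_0]
\]
does not depend on $B$. Since $B_t$ has full support, $\EE[u(t)\mid u_0]$ is constant in space. Letting $t\to0$, we find that $u_0$ is almost surely constant in space. By stationarity and continuity, so is $u(t)$ for all $t$. But $e^{-G}u$ is $C^1$ in $t>0$. Taking the ratio of its values at two points, we see that $W_t(x)-W_t(x')$ is $C^1$ in $t$ for all $x,x'$. This contradicts (A2).

We can thus choose $\eta>0$ and $R$ such that
\[
\eta':=\PP(Y_0\ge\eta)-4Q(\gn g>R)>0 .
\]
For $k\ge1$ let $\Omega_k\in\cH_0$ be the event that $\gn{g'^{\,j}}\le R$ for $k-1\le j\le k+2$. On $\Omega_k$, Lemma~\ref{lem-bounds} bounds $u'$ on $[k,k+3]$ in terms of $R$. By \eqref{gap}, Lemma~\ref{lem-linear}(3) and the law of total variance, there is a constant $c_R>0$ such that on $\Omega_k$, for $t\in[k+2,k+3]$,
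\[
\min_Dw(t)\ge c_R\int_k^{k+1}\!\!\int_DV\,dx\,ds\ge c_R\,\EE[Y_k\mid\cH_0].
\]
Hence $\EE\min_Dw(t)\ge c_R\,\EE[Y_k1_{\Omega_k}]\ge c_R\eta\eta'$ for all $t\ge3$.

Divide \eqref{exchange} by $T$ and let $T\to\infty$. Since $\lambda(a+\delta)\ge\lambda(a)>0$, Proposition~\ref{prop-Lambda} applies to both $u$ and $u'$. We obtain
\[
\Lambda(a,b+\delta)\ge\Lambda(a+\delta,b)+c_R\eta\eta' ,
\]
which proves (1).

\smallskip
\emph{Step 5: the sign.} Let $b\ne a$, and put $d=(a+b)/2$ and $\delta=|b-a|/2$. If $b>a$, then (1) gives
\[
\Lambda(a,b)=\Lambda(a,d+\delta)>\Lambda(d,d)=0 .
\]
If $b<a$ and $\lambda(b)>0$, then $\lambda(d)>0$, and (1) gives
\[
0=\Lambda(d,b+\delta)>\Lambda(d+\delta,b)=\Lambda(a,b).
\]
If $b<a$ and $\lambda(b)\le0$, then $\Lambda(a,b)\le\lambda(b)-\alpha(a)<0$.
\end{proof}

The proofs of the other two theorems rest on the following consequence.

\begin{lemma}\label{lem-no-coexistence}
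For every ergodic measure $\mu$, the set $S(\mu)$ has at most one element.
\end{lemma}

\begin{proof}
Suppose that $S=S(\mu)$ has at least two elements. Put $j=\max S$ and $S'=S\setminus\{j\}$. By Proposition~\ref{prop-lambda}, $\lambda(d_j)>0$. Let $f\in C_{++}$ be the $j$th component of the point given by Proposition~\ref{prop-support}. Let $u$ solve \eqref{logistic} with $a=d_j$ and $u(0)=f$, and let $A(t)$ be as in Lemma~\ref{lem-tracking}. By Theorem~\ref{thm-invasion} there is $\theta>0$ with $\Lambda(d_j,d_i)<-\theta$ for all $i\in S'$. Put
\begin{gather*}
y_*(t)=e^{1/\theta}\Bigl(e^{-A(t)}+\int_0^te^{A(s)-A(t)-\theta s}\,ds\Bigr),\\
K_1=\sup_{t\ge0}e^{\theta t}\sum_{i\in S'}\norm{\Phi^{d_i}_u(t,0)1},\qquad
K_2=\int_0^\infty\norm{u(t)}\,y_*(t)\,dt .
\end{gather*}
The variables $K_1\ge|S'|$ and $K_2$ depend only on $W$. They are almost surely finite by Proposition~\ref{prop-Lambda} and \eqref{growth}, since $y_*$ decays exponentially. Choose $\eta>0$ such that the event $\Omega_*=\{\eta K_1e^{K_2}<1\}$ has positive probability.

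Start the chain with law $\mu$. By Proposition~\ref{prop-support}, the conditions
\[
\norm{f/u_j(0)-1}<1,\qquad\norm{u_i(0)}<\eta\quad(i\in S')
\]
hold with positive probability, and they are independent of $\Omega_*$. Suppose that they hold and that $\Omega_*$ occurs. We claim that $\rho=\sum_{i\in S'}u_i$ satisfies $\norm{\rho(t)}<e^{-\theta t}$ for all $t\ge0$.

This is true at $t=0$. Suppose that it holds on $[0,t)$. Lemma~\ref{lem-tracking} gives $\norm{u/u_j-1}\le y_*$ on $[0,t]$, so on that interval
\[
U\ge u_j\ge\frac{u}{1+y_*}\ge u-\norm u\,y_* .
\]
By Lemma~\ref{lem-linear}(1), $u_i(t)\le\eta e^{K_2}\Phi^{d_i}_u(t,0)1$ for $i\in S'$. Hence
\[
\norm{\rho(t)}\le\eta K_1e^{K_2}e^{-\theta t}<e^{-\theta t},
\]
and the claim follows by continuity.

Thus, for $i\in S'$, the strictly positive stationary sequence $\int u_i(k)$ tends to zero with positive probability. This contradicts the Poincar\'e recurrence theorem.
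\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-robust}]
Let $\mu$ be ergodic for the white chain. By Lemma~\ref{lem-no-coexistence}, either $S(\mu)=\emptyset$ or $S(\mu)=\{j\}$ for some $j$. In the first case $\int\bar\kappa_n\,d\mu=\lambda(d_n)>0$. In the second case $\int\bar\kappa_n\,d\mu=\Lambda(d_j,d_n)$ by \eqref{single}. This is positive for $j<n$ by Theorem~\ref{thm-invasion}, and zero for $j=n$.

Consequently, if $\mu$ is any invariant measure with $\int\bar\kappa_n\,d\mu\le0$, then almost all its ergodic components have $S=\{n\}$, and
\begin{equation}\label{values}
\int\bar\kappa_i\,d\mu=\Lambda(d_n,d_i)\quad(1\le i\le n),\qquad\int\bar\chi\,d\mu=\alpha(d_n).
\end{equation}
Since $\cM$ is compact, there is an integer $l$ such that \eqref{values} holds with errors at most $\eta/2$ for every $\mu\in\cM$ satisfying
\begin{equation}\label{almost}
\int\bar\kappa_n\,d\mu\le\frac1l,\qquad
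\Bigl|\int(\overline{f_j\circ F}-f_j)\,d\mu\Bigr|\le\frac1l\quad(1\le j\le l).
\end{equation}
Indeed, a limit point of counterexamples as $l\to\infty$ would be an invariant measure with $\int\bar\kappa_n\,d\mu\le0$ that violates \eqref{values}.

Choose $\varepsilon$ so that Lemma~\ref{lem-occupation} holds, with tolerance $\min(\eta/2,1/(2l))$, for the finitely many functions $\chi$, $\kappa_1,\dots,\kappa_n$ and $f_1\circ F,\dots,f_l\circ F$. Let $G$ be $(\varepsilon,M)$-close to white. By \eqref{tele1}, \eqref{tele2} and \eqref{growth}, almost surely $\mu_K$ belongs to $\cM$ and satisfies \eqref{almost} for all large $K$. Hence all limit points of the time averages of $\kappa_i$ and $\chi$ are within $\eta$ of the values in \eqref{values}. The theorem follows from \eqref{tele2}, \eqref{sup-mass} and the definition of $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-exclusion}]
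(1) The white environment is $(0,M)$-close to white for some $M$, so Theorem~\ref{thm-robust} applies to it for every $\eta>0$. This gives the stated exponents, which are negative by Theorem~\ref{thm-invasion}. Thus $\rho=\sum_{i<n}u_i$ decays exponentially. The assertion about $u_n$ follows from Proposition~\ref{prop-Lambda}(1) and Lemma~\ref{lem-tracking}, applied from time $1$ on.

(2) Since $\lambda$ is nondecreasing, $\lambda(d_i)\le0$ for all $i$. By Proposition~\ref{prop-lambda}, every invariant measure is carried by $\{U_\xi=0\}$. Apply \eqref{limit-points} and Lemma~\ref{lem-occupation} with the admissible function $\varphi(\xi,g)=\int_0^1\norm{U(t)}\,dt$.
\end{proof}

\begin{remark}
The following coefficients satisfy Definition~\ref{def-close} with a fixed $M$ and arbitrarily small $\varepsilon$.
\begin{itemize}
\item[(1)] $c=r+m(x)+\dot W$, with $\norm m_{C^3}$ small. For nonconstant $m$ and without the noise, the slower of two viable species would win by \cite{DHMP}.
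\item[(2)] $c=r+(W_t-W_{t-h})/h$, with $W$ two-sided and $h$ small. Here $\dist(Q_k,Q)$ is at most the conditional expectation of the distance in $\cG$ between $g^k$ and the corresponding white piece. Both conditions follow from the ergodic theorem and Jensen's inequality.
\item[(3)] Suppose that finitely many $\sigma_p$ are nonzero. Replace each $\dot\beta_p$ and $\dot{\tilde\beta}_p$ by an independent copy of $h^{-1/2}\sum_{j\in\mathbb Z}s_j\phi(t/h-j-\omega)$, with $h$ small. Here the $s_j$ are independent symmetric signs, $\omega$ is uniform on $[0,1]$, and $\phi\in C_c^\infty(0,1)$ has integral one. The two conditions follow from Donsker's theorem and Hoeffding's maximal inequality. The resulting $c$ is stationary, ergodic and bounded with all its derivatives, as required of the coefficients in \cite{MS}.
\end{itemize}
\end{remark}

\begin{remark}\label{rem-sharp}
A bounded coefficient cannot favor the faster diffuser for all rates at once. Let $c$ be bounded and smooth, and let $u$ be a bounded positive solution of \eqref{logistic}, not constant in space, such that $(c,u)$ is stationary and ergodic. Averaging the equation for $\int\ln u$ in time gives
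\[
\EE\int(c-u)=-a\,\EE\int|\nabla\ln u|^2<0 .
\]
By the Poincar\'e inequality, solutions of \eqref{invader} satisfy
\[
\frac12\frac{d}{dt}\ln\int v^2\le\int(c-u)+\frac{C\norm{c-u}^2}{b}.
\]
So the invasion exponent is negative for all large $b$. Theorem~\ref{thm-invasion} shows that this reversal does not occur for white noise, however weak.
\end{remark}

\end{document}
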